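\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\LARGE On the Degeneration of the Kobayashi Metric}\\[2mm]
{\LARGE on Complements of Hypersurfaces:}\\[2mm]
{\LARGE The Case of $n+1$ or More Components}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\tableofcontents

\section{Introduction}

Holomorphic discs in a hyperbolic manifold cannot be arbitrarily large.
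For the sphere minus three points, the theorems of Landau and Schottky say
how large they can be. In higher dimension hyperbolicity is usually proved
by excluding entire curves and applying Brody's lemma, and the size of the
discs remains unknown. The main test case has been the following conjecture
of Kobayashi and Zaidenberg (cf.\ \cite{DSW}).

\medskip
{\bf Conjecture:} {\it Let $d_1+\dots+d_k\ge 2n+1$. For all tuples of
hypersurfaces $C_1,\dots,C_k\subset\PP_n$ of degrees $d_1,\dots,d_k$
outside a proper algebraic set, $\PP_n\setminus\bigcup C_i$ is complete
hyperbolic and hyperbolically embedded.}
\medskip

The case of hyperplanes is classical, see Green \cite{Gr}. Dethloff,
Schumacher and Wong \cite{DSW,DSW2} proved the conjecture for three plane
curves none of which is a line. They also treated three curves on a very
general surface of degree at least five in $\PP_3$. Berteloot and Duval
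\cite{BD} approached the plane case by renormalization. Noguchi, Winkelmann
and Yamanoi \cite{NWY} proved the algebraic degeneracy of entire curves
omitting $n+1$ transversal hypersurfaces of total degree at least $n+2$.
For slowly moving hypersurfaces see Guo, Sun and Wang \cite{GSW}. In recent
preprints Guo, Hou and Xie prove the whole conjecture for $n=2$
\cite[Theorem 1.6]{GHX1} and, for large $n$, the hyperbolicity of the
complement of almost every hypersurface of degree at least $2n+1$
\cite{GHX2}.

These theorems do not say how the Kobayashi metric depends on the
hypersurfaces. The closest result of that kind known to us is due to Cherry
and Eremenko \cite{CE}, who bound the metric explicitly from below for
$2n+1$ hyperplanes. We determine the order of this dependence for three
plane curves, and more generally for $k\ge n+1$ hypersurfaces in $\PP_n$,
in the whole range of degrees of the conjecture.

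Let $u=(F_1,\dots,F_k)$ be the tuple of equations, normalized by $\|u\|=1$,
and let $X_u$ be the complement. Put
$$
\lambda(u)=\sup\{\|f'(0)\| : f:\Delta\to X_u \text{ holomorphic}\},
$$
where $\Delta$ is the unit disc and the norm is that of Fubini--Study. Thus
$1/\lambda(u)$ is the infimum of the Kobayashi metric on unit vectors. Our
first main result is Theorem~\ref{main}. It provides an algebraic set
$\Sigma$ of tuples, which is proper exactly when $\sum d_i\ge2n+1$. Among
the normal crossing configurations, $\Sigma$ consists precisely of those
whose complement is not hyperbolically embedded. On every compact set of
normal crossing configurations,
\begin{equation}\label{law}
K^{-1}\log\frac{2}{\operatorname{dist}(u,\Sigma)}\ \le\ \lambda(u)\ \le\
K\log\frac{2}{\operatorname{dist}(u,\Sigma)} .
\end{equation}
The same holds on complete intersections. For three curves cut out on a
surface in $\PP_3$, the condition on the degrees is that all four add up to
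at least six (Theorem~\ref{three}).

The second main result, Theorem~\ref{area}, is uniform on the whole
parameter space. There is a constant $K$, depending only on $n$ and the
degrees, such that every holomorphic $f:\Delta\to X_u$ satisfies
\begin{equation}\label{lawarea}
\int_{|z|<1/2}f^*\omega_{FS}\ \le\
K\log\frac{2}{\operatorname{dist}(u,\Sigma)} .
\end{equation}
The logarithm is optimal for all degrees. The hypersurfaces may have
arbitrary singularities, and $\PP_n$ may be replaced by a projective
variety. All equations may even depend holomorphically on $z$, and no
nondegeneracy of $f$ is assumed.

For $n=2$ the qualitative content of these theorems is known, and what is
new is the estimates. There are two limitations. Our constants are not
explicit, and we prove no upper bound for $k\le n$. For $k<n$ the upper
bound in (\ref{law}) is in fact false, whatever proper algebraic set
$\Sigma$ one takes (Remark~\ref{sharp}). Whether (\ref{lawarea}) holds for
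$k\le n$ is left open.

The proof uses neither entire curves nor a Second Main Theorem. Given discs
which violate (\ref{lawarea}), we attach a subharmonic limit function to
every differential polynomial in the discs and in the coefficients of the
equations. Limits of this type come from Eremenko and Sodin \cite{ES}.
After magnification at a suitable point the $F_i\circ f$ behave like
exponentials, as in \cite{BD}. We then show that the coordinates of $f$
satisfy linear differential equations up to exponentially small errors.
This makes them finite sums of exponentials, and yields an algebraic curve
which should not exist. The model for this step is Ritt's work on algebraic
combinations of exponentials \cite{Ri}; compare also the use of Puiseux
series by Corvaja and Zannier \cite{CZ}.

Section~2 recalls what we need about subharmonic functions, and section~3
introduces $\Sigma$. The central argument occupies section~4. In section~5
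we deduce that $\Sigma$ is algebraic, prove (\ref{lawarea}), and find the
degrees for which $\Sigma$ is proper. The estimates for the Kobayashi
metric follow in section~6.

\section{Some Tools from Potential Theory}

We write $\Delta(p,r)$ for the disc with centre $p$ and radius $r$, and
$\Delta_r=\Delta(0,r)$. Riesz measures are normalized so that $\log|z|$ has
mass one. Let $f=[x]:\Delta\to\PP_N$ be holomorphic, where
$x:\Delta\to\CC^{N+1}\setminus\{0\}$. Its Fubini--Study area measure
$\mu_f$ is the Riesz measure of $\log\|x\|$. We put
$$
A(f)=\mu_f(\Delta_{1/2}),\qquad \|f'\|=\|x\wedge x'\|/\|x\|^2 .
$$

The constant $-\infty$ counts as a subharmonic function. For subharmonic
functions on a domain, $v_j\to v$ means convergence in $L^1_{loc}$ if
$v\not\equiv-\infty$, and locally uniform convergence otherwise. Finite
sums and maxima commute with such limits. An inequality between two
subharmonic functions which holds almost everywhere holds everywhere. The
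following is in \cite[Theorems 3.2.12 and 3.2.13]{Ho}.

\begin{lem}\label{sh}
A sequence of subharmonic functions which is locally uniformly bounded
above has a convergent subsequence. If $v_j\to v$, then
$\limsup_j\sup_Ev_j\le\sup_Ev$ for every compact set $E$. If moreover
$v\not\equiv-\infty$, then $\nabla v_j\to\nabla v$ in $L^1_{loc}$, and the
Riesz measures converge weakly.
\end{lem}

\begin{lem}\label{doubling}
There is an absolute constant $K$ such that for every non-constant $f$
there is a disc $\Delta(p,2r)\subset\Delta_{3/4}$ with
$$
\mu_f(\Delta(p,2r))\le K\mu_f(\Delta(p,r)),\qquad
A(f)\le Kr^2\mu_f(\Delta(p,r)).
$$
\end{lem}

\begin{proof}
Put $r(z)=(3/4-|z|)/4$. Let $p$ maximize $r(z)^2\mu_f(\Delta(z,r(z)))$ on
$|z|\le3/4$, and let $r=r(p)$. On $\Delta(p,2r)$ we have $r(z)\ge r/2$. So
this disc is covered by a bounded number of discs $\Delta(z,r(z))$, each of
measure at most $4\mu_f(\Delta(p,r))$. The second inequality follows in the
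same way from $r(z)\ge1/16$ on $\Delta_{1/2}$.
\end{proof}

\begin{lem}\label{edge}
Let $U$ be the maximum of finitely many harmonic functions $h_i$ on
$\Delta$, and assume that $U$ is not harmonic. Then there is a point $z_0$
such that the gradients $\nabla h_i(z_0)$ of the functions with
$h_i(z_0)=U(z_0)$ lie on one real affine line and are not all equal.
\end{lem}

\begin{proof}
Consider the non-constant differences $h_i-h_l$. Their critical points form
a countable set. So do the points where two of them vanish with linearly
independent gradients. Since $U$ is continuous, its Riesz measure has no
atoms, so its support contains a point $z_0$ outside both sets. At least
two distinct functions $h_i$ attain the maximum at $z_0$, for otherwise $U$
would be harmonic near $z_0$. This point has the required property.
\end{proof}

In section~6 we use the corona theorem with its polynomial bound
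\cite[Chapter VIII]{Ga}.

\begin{theo}[Carleson]\label{corona}
Let $g_1,\dots,g_r$ be holomorphic on $\Delta$, with
$0<\rho\le\max_l|g_l|\le1$ everywhere. Then there are holomorphic functions
$e_l$ with $\sum e_lg_l=1$ and $|e_l|\le K\rho^{-K}$, where $K$ depends
only on $r$.
\end{theo}

\section{Setup and Basic Properties}

Fix $N\ge1$, $s\ge0$, $k\ge1$ and positive integers $a_1,\dots,a_s$,
$d_1,\dots,d_k$. Put $a=\sum a_l$ and $d=\sum d_i$. Let $\cC$ be the vector
space of {\em configurations}
$$
u=(G_1,\dots,G_s,F_1,\dots,F_k)
$$
of forms of these degrees in $x=(x_0,\dots,x_N)$. We give $\cC$ the
Euclidean norm of the coefficients, so that $|F_i(x)|\le\|u\|\|x\|^{d_i}$.
By $\QQ[u]$ we mean the ring of rational polynomials in the coefficients.
Let
$$
\bar X_u=\{G_1=\dots=G_s=0\}\subset\PP_N,\quad
C_i=\bar X_u\cap\{F_i=0\},\quad X_u=\bar X_u\setminus\textstyle\bigcup C_i .
$$
A {\em base point} of $u$ is a point of $C_1\cap\dots\cap C_k$. The
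configurations with a base point form an algebraic set $\cB\subset\cC$,
defined over $\QQ$.

\begin{defi}
A {\em $\CC^*$-curve} of $u$ is a polynomial $x(t)=\sum p_lt^l$, with
$p_l\in\CC^{N+1}$ and at least two $p_l$ nonzero, such that
\begin{equation}\label{curve}
G_l(x(t))=0\quad(1\le l\le s),\qquad F_i(x(t))=c_it^{m_i}\quad(1\le i\le k)
\end{equation}
for some $c_i\in\CC$ and integers $m_i\ge0$. Let $\Sigma_m$ be the set of
configurations which have a base point or a $\CC^*$-curve of degree at most
$m$. We put
$$
\Sigma=\textstyle\bigcup_m\Sigma_m,\qquad
\delta(u)=\operatorname{dist}(u,\Sigma).
$$
\end{defi}

The set $\Sigma$ is a cone containing $0$, so $\delta(u)\le\|u\|$.

Suppose that $u\notin\cB$. Then some $c_i$ in (\ref{curve}) is nonzero, and
so $x(t)$ has no zero in $\CC^*$. The morphism $[x]:\CC^*\to\bar X_u$ is
not constant, since otherwise $x(t)$ would be a monomial times a fixed
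vector. Each $C_i$ either contains its image or misses it. Conversely,
every non-constant morphism with this property is given by a $\CC^*$-curve.

We call a $\CC^*$-curve {\em normalized} if $\max_l\|p_l\|=1$ and the
maximum is attained at least twice. Any $\CC^*$-curve can be normalized by
passing to $\beta x(\rho t)$ with suitable $\beta,\rho>0$.

\begin{lem}\label{closed}
Each $\Sigma_m$ is an algebraic set defined over $\QQ$.
\end{lem}

\begin{proof}
By Chevalley's theorem it is constructible over $\QQ$, so it suffices to
show that it is closed in the usual topology. Normalized polynomials of
degree at most $m$ form a compact set. Only finitely many exponents $m_i$
need be considered, and (\ref{curve}) passes to the limit.
\end{proof}

\begin{lem}\label{null}
Let $Q\in\QQ[u]$ vanish on $\cB$. Then there are $K,e>0$ such that
$$
K^{-1}|Q(u)|^e\,\|x\|\le\max_i|F_i(x)|^{1/d_i}\le\|x\|
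$$
whenever $\|u\|\le1$ and $G_1(x)=\dots=G_s(x)=0$.
\end{lem}

\begin{proof}
We may assume $\|x\|=1$. By the Nullstellensatz there is an $e$ such that
all $(Qx_l)^e$ lie in the ideal of $\QQ[u,x]$ generated by the $G$'s and
$F$'s. Hence $|Q(u)|^e\le K\max|F_i(x)|$. Finally
$|F_i(x)|\le|F_i(x)|^{1/d_i}\le1$.
\end{proof}

\begin{defi}
A {\em moving disc} is a holomorphic map $(u,f):\Delta\to\cC\times\PP_N$
with $\|u(z)\|\le1$ and $f(z)\in\bar X_{u(z)}$ for all $z$. Write $f=[x]$
and evaluate the forms $F_i$ of $u(z)$ at $x(z)$. We denote by $\nu(u,f)$
the total number of zeros in $\Delta$, with multiplicity, of those of these
$k$ functions which do not vanish identically.
\end{defi}

\section{Algebraic Curves from Large Discs}

Our upper bounds rest on the following theorem.

\begin{theo}\label{key}
Let $(u_j,f_j)$ be moving discs with $A_j=A(f_j)\to\infty$ and
$\nu(u_j,f_j)=o(A_j)$. Then there is a configuration $u^*\in\Sigma$ such
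that for every $Q\in\QQ[u]$:
\begin{itemize}
\item[i)] if $\log|Q(u_j(0))|=o(A_j)$, then $Q(u^*)\ne0$;
\item[ii)] if $Q\circ u_j\equiv0$ for all $j$, then $Q(u^*)=0$.
\end{itemize}
\end{theo}

The proof takes up this section. We pass to subsequences freely. Only
countably many sequences of functions will occur, so a diagonal process
makes all of them converge.

\medskip
{\bf First step: the limit potentials.}
Choose $\Delta(p_j,2r_j)$ for $f_j$ by Lemma~\ref{doubling}, and put
$T_j=\mu_{f_j}(\Delta(p_j,r_j))$. Then $A_j/r_j^2=O(T_j)$, and in particular
$T_j\to\infty$. We map $\Delta(p_j,2r_j)$ affinely onto $\Delta$ and keep
the names $u_j,f_j$. Now $\mu_{f_j}(\Delta_{1/2})=T_j$ and
$\mu_{f_j}(\Delta)=O(T_j)$. After multiplication by a holomorphic function
without zeros, a representative $x^j$ of $f_j$ satisfies
$$
\log\|x^j(z)\|=\int_\Delta\log|z-\zeta|\,d\mu_{f_j}(\zeta).
$$
So the functions $T_j^{-1}\log\|x^j\|$ are bounded above and bounded in
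$L^1$. We may assume that they converge to a subharmonic function
$U\not\equiv-\infty$. Its Riesz measure has mass at least one on
$\bar\Delta_{1/2}$, so $U$ is not harmonic. We may also assume that the
limits
$$
h_i=\lim\frac{\log|F_i(x^j)|}{d_iT_j},\qquad
v_Q=\lim\frac{\log|Q(u_j)|}{T_j}\quad(Q\in\QQ[u])
$$
exist. Here $F_i$ has the coefficients $u_j(z)$. By the assumption on
$\nu$, each $h_i$ is harmonic or identically $-\infty$.

We have $v_Q\le0$. By the maximum principle, either $v_Q\equiv0$ or $v_Q<0$
everywhere. Therefore $\mathfrak q=\{Q:v_Q<0\}$ is a prime ideal of
$\QQ[u]$. Let $u^*\in\cC$ be a point whose ideal over $\QQ$ is exactly
$\mathfrak q$. Then ii) is clear. Let $Q$ be as in i), with $|Q|\le K$ on
the unit ball. By the sub-mean value inequality, the integral of the
non-negative function $\log(K/|Q(u_j)|)$ over the original disc is
$o(A_j)$. Its integral over the rescaled disc is then
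$o(A_j/r_j^2)=o(T_j)$. So $v_Q\equiv0$, which proves i).

It remains to show that $u^*\in\Sigma$, and we may assume $u^*\notin\cB$.
Then some $Q$ vanishing on $\cB$ has $v_Q\equiv0$, and Lemma~\ref{null}
gives
$$
U=\max_ih_i .
$$
Take $z_0$ from Lemma~\ref{edge}, let $J=\{i:h_i(z_0)=U(z_0)\}$, and fix
$i_0\in J$. We multiply $x^j$ by $e^{-T_j\varphi}$, where $\varphi$ is
holomorphic with real part $h_{i_0}$. This subtracts $h_{i_0}$ from $U$ and
from all $h_i$. We then translate $z_0$ to $0$, rotate, and restrict to a
small disc about $0$. After this,
\begin{equation}\label{slopes}
h_i(z)=\alpha_i\re z+O(|z|^2)\quad(i\in J),\qquad h_i(0)<0\quad(i\notin J),
\end{equation}
with real numbers $\alpha_i$ which are not all equal. In particular
$U(z)\le K|z|$.

\medskip
{\bf Second step: magnification.}
Let $R$ be the ring of differential polynomials over $\QQ$ in the
coordinates of $u$ and in $x_0,\dots,x_N$. It is countable. For $P\in R$
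let $P_j$ be the holomorphic function obtained by substituting $u_j$ and
$x^j$. By Cauchy's estimates the functions $T_j^{-1}\log|P_j|$ are locally
uniformly bounded above. We may assume that they converge to a subharmonic
function $v_P$. We have $v_c=0$ for $c\in\QQ^*$, and
\begin{equation}\label{rules}
v_{PQ}=v_P+v_Q,\qquad v_{P+Q}\le\max(v_P,v_Q),\qquad v_{P'}\le v_P .
\end{equation}
For the last rule, Cauchy's estimate and Lemma~\ref{sh} give
$v_{P'}(z)\le\sup_{|\zeta-z|\le\varepsilon}v_P(\zeta)$ for every small
$\varepsilon>0$, and $v_P$ is upper semicontinuous. Since the generators
satisfy $v\le K|z|$, the rules imply $v_P(z)\le K_P|z|$ for all $P$.

Hence there is a sequence $\rho_m\to0$ such that
$$
w_P(z)=\lim_{m\to\infty}\rho_m^{-1}v_P(\rho_mz)
$$
exists, as a subharmonic function on $\CC$, for every $P\in R$.

\begin{lem}\label{w}
The functions $w_P$ obey the rules {\rm(\ref{rules})}. Moreover:
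\begin{itemize}
\item[a)] If $v_P(0)<0$, then $w_P\equiv-\infty$. Otherwise $w_P(0)=0$.
\item[b)] If $w_P,w_Q\not\equiv-\infty$ and $w_{P'Q-PQ'}\equiv-\infty$, then
$w_P=w_Q$.
\end{itemize}
\end{lem}

We postpone the proof to the end of the section.

\medskip
{\bf Third step: a differential field.}
The set $\mathfrak p=\{P:w_P\equiv-\infty\}$ is a prime differential ideal
of $R$ with $\mathfrak p\cap\QQ[u]=\mathfrak q$. The function $w_P$ depends
only on the class of $P$ modulo $\mathfrak p$. Let $S$ be the localization
of $R/\mathfrak p$ at all elements $Q$ for which $w_Q$ is harmonic, and put
$w_{P/Q}=w_P-w_Q$. Then $S$ is a countable differential domain on which the
rules (\ref{rules}) hold. For $0\ne g\in S$ the function $w_g$ is
subharmonic and $w_g(0)=0$. If $w_g$ is harmonic, then $g$ is a unit. Let
$$
L=\{g\in S: w_g\le0\}.
$$
By the maximum principle $w_g\equiv0$ for all nonzero $g\in L$. Hence $L$ is
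a differential field, and
\begin{equation}\label{liouville}
g\in S,\quad w_g<0\ \text{almost everywhere}\quad\Longrightarrow\quad g=0 .
\end{equation}

The classes of the coordinates of $u$ lie in $L$. They form a configuration
$\bar u$ over $L$ whose ideal over $\QQ$ is $\mathfrak q$. In particular
$\bar u$ has no base point over the algebraic closure $\bar L$. From now on
$G_l,F_i$ are the forms of $\bar u$, and $x\in S^{N+1}$ is the class of the
vector of variables. We have $G_l(x)=0$. By (\ref{slopes}), $F_i(x)=0$ for
$i\notin J$, while for $i\in J$ the element $F_i(x)$ is a unit with
$w_{F_i(x)}=d_i\alpha_i\re z$.

Let $\Gamma\subset\RR$ be the group generated by the $d_i\alpha_i$,
$i\in J$. It is free, so there is a homomorphism $\gamma\mapsto t^\gamma$
from $\Gamma$ to the units of $S$ with $w_{t^\gamma}=\gamma\re z$. Then
\begin{equation}\label{mono}
F_i(x)=c_it^{d_i\alpha_i},\quad c_i\in L^*\quad(i\in J),\qquad
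\theta_\gamma:=(t^\gamma)'/t^\gamma\in L .
\end{equation}
For a finite sum $g=\sum c_\gamma t^\gamma$ with coefficients in $L$, the
rules give
$$
w_g(z)=\max\{\gamma\re z:c_\gamma\ne0\}\qquad(\re z\ne0).
$$
So these sums form a copy of the group algebra $L[\Gamma]$. Let $E_0$ be its
field of fractions. It is a differential field, with two non-archimedean
absolute values determined by
$$
\log\Big|\sum c_\gamma t^\gamma\Big|_\pm=\max\{\pm\gamma:c_\gamma\neq0\}.
$$

Since $\bar u$ has no base point, the polynomial ring over $L$ in $N+1$
variables is finite over the subalgebra generated by the $G$'s and $F$'s.
Hence $E=E_0(x_0,\dots,x_N)$ is a finite extension of $E_0$, and so it is
closed under the derivation. Since $S$ is countable, for almost every $z$
all the numbers $w_g(z)$, $g\ne0$, are finite. For such $z$ with
$\pm\re z>0$, the map
\begin{equation}\label{abs}
g\longmapsto\exp\big(w_g(z)/|\re z|\big)
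\end{equation}
defines an absolute value on the field of fractions of $S$, hence on $E$,
which extends $|\ |_\pm$.

\medskip
{\bf Fourth step: a linear differential equation.}
Let $\Gamma_\QQ$ be the rational span of $\Gamma$. Let $\cN_\pm$ be the
field of formal series $\sum_{\gamma\in\Gamma_\QQ}c_\gamma t^\gamma$,
$c_\gamma\in\bar L$, which for every real $b$ have only finitely many terms
with $\pm\gamma\ge b$. It contains $E_0$ and is complete for $|\ |_\pm$. Its
value group is divisible, and its residue field is algebraically closed of
characteristic zero. Therefore $\cN_\pm$ is algebraically closed. We extend
$\gamma\mapsto\theta_\gamma$ linearly to $\Gamma_\QQ$ and differentiate
termwise:
$$
(c\,t^\gamma)'=(c'+\theta_\gamma c)\,t^\gamma .
$$
This derivation extends that of $E_0$, and $|g'|_\pm\le|g|_\pm$.

Consider the finitely many $E_0$-embeddings $\sigma$ of $E$ into $\cN_+$ or
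$\cN_-$. They commute with the derivations, because a derivation extends
uniquely to an algebraic extension in characteristic zero. Every extension
of $|\ |_\pm$ to $E$ is induced by one of them, because $\cN_\pm$ is
complete and algebraically closed.

Let $y$ be one of $x_0,\dots,x_N$. For each $\sigma$ write
$\sigma(y)=p_\sigma+q_\sigma$, where $p_\sigma$ is a finite sum and
$|q_\sigma|_\pm<1$. The coefficients of all $p_\sigma$ lie in a finite
extension of $L$. So the tuple $(p_\sigma)_\sigma$ and its derivatives span
a finite dimensional vector space over $L$. Thus there is a nonzero linear
differential operator $\Lambda$ with coefficients in $L$ which annihilates
every $p_\sigma$. It follows that
$$
|\sigma(\Lambda y)|_\pm=|\Lambda q_\sigma|_\pm<1\qquad\text{for all }\sigma .
$$
In particular $\Lambda y\in S$ is smaller than one for each of the absolute
values (\ref{abs}). By (\ref{liouville}),
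$$
\Lambda y=0 .
$$

We claim that the constants of $\cN_+$ lie in $\bar L$. Otherwise
$(ct^\gamma)'=0$ for some $c\in\bar L^*$ and $\gamma\neq0$. After taking a
power we have $\gamma\in\Gamma$. Let $e=[L(c):L]$, and let $\tilde c\in L^*$
be the norm of $c$. Taking the trace of $c'/c=-\theta_\gamma$ gives
$\tilde c'/\tilde c=-e\theta_\gamma$. So $g=\tilde c\,t^{e\gamma}\in S$
satisfies $g'=0$ and $w_g=e\gamma\re z\not\equiv0$. Writing $g=P/Q$, we get
a contradiction to Lemma~\ref{w}~b).

Now fix one embedding $\sigma:E\to\cN_+$. The operator $\Lambda$ preserves
each line $\bar Lt^\gamma$, so it annihilates every term of $\sigma(y)$. By
the claim, the nonzero terms are linearly independent over the constants.
Their number is therefore at most the order of $\Lambda$. We conclude that
$$
\sigma(x)=\sum_{\gamma\in Z}p_\gamma t^\gamma,\qquad
0\neq p_\gamma\in\bar L^{N+1},
$$
with a finite set $Z\subset\Gamma_\QQ$. This set has at least two elements,
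by (\ref{mono}) and because the $\alpha_i$ are not all equal.

Choose a $\QQ$-linear map $\ell:\Gamma_\QQ\to\QQ$ which is injective and
integer valued on $Z$. Substitute $t^{\ell(\gamma)}$ for $t^\gamma$, where
$t$ is now a variable, and multiply $\sigma(x)$ by a large power of $t$.
The substitution is a ring homomorphism, so the result is a solution of
(\ref{curve}) for $\bar u$ with at least two terms. Embed the countable
field $\bar L$ into $\CC$. The image of $\bar u$ lies in some $\Sigma_m$ and
has the same ideal over $\QQ$ as $u^*$. By Lemma~\ref{closed},
$u^*\in\Sigma_m$. This proves Theorem~\ref{key}. \qed

\begin{proof}[Proof of Lemma~\ref{w}]
The rules pass to the limit. If $v_P(0)<0$, then $v_P$ is below a negative
constant near $0$, and $w_P\equiv-\infty$. Otherwise $v_P(0)=0$. Then the
means of $v_P$ over discs about $0$ are non-negative, and the same follows
for $w_P$. Together with $w_P\le K_P|z|$ this gives $w_P(0)=0$.

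For b) put $W=P'Q-PQ'$. By a) we have $v_W(0)<0$. So there are $c>0$ and a
disc about $0$ on which $|W_j|\le e^{-2cT_j}$ for large $j$. Let $\Omega$ be
the subset of this disc where $v_P+v_Q>-c$. On $\Omega$ the functions
$$
\frac{W_j}{T_jP_jQ_j}=
2\frac{\partial}{\partial z}\,\frac{\log|P_j|-\log|Q_j|}{T_j}
$$
tend to zero in measure. By Lemma~\ref{sh}, $\nabla v_P=\nabla v_Q$ almost
everywhere on $\Omega$.

On any fixed disc in $\CC$ the functions $\rho_m^{-1}(v_P+v_Q)(\rho_mz)$ are
bounded in $L^1$. For large $m$ they are at most $-c/\rho_m$ at the points
with $\rho_mz\notin\Omega$. So the measure of the set of these points tends
to zero. A second application of Lemma~\ref{sh} gives
$\nabla w_P=\nabla w_Q$ almost everywhere. Hence $w_P$ and $w_Q$ differ by
a constant, which is zero by a).
\end{proof}

\section{Application to Families and Complete Intersections}

\begin{theo}\label{alg}
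There is an $m$ with $\Sigma=\Sigma_m$. In particular $\Sigma$ is an
algebraic set defined over $\QQ$.
\end{theo}

\begin{proof}
Let $Z$ be one of the finitely many irreducible components of the closure
of $\Sigma$ in the Zariski topology over $\QQ$. It suffices to show that $Z$
lies in some $\Sigma_m$, and we may assume $Z\not\subset\cB$. Let
$Q_1,Q_2,\dots$ be all elements of $\QQ[u]$ which do not vanish identically
on $Z$, numbered so that $Q_1$ vanishes on $\cB$. The set $\Sigma\cap Z$ is
a cone, and it is dense in $Z$. So there are $u_j\in\Sigma\cap Z$ with
$\|u_j\|\le1$ and $(Q_1\cdots Q_j)(u_j)\ne0$.

Each $u_j$ has no base point, and so it has a $\CC^*$-curve $x^j(t)$. Put
$f_j(z)=[x^j(e^{R_jz})]$. Then $(u_j,f_j)$ is a moving disc with constant
$u_j$ and $\nu=0$. Its area tends to infinity with $R_j$, by periodicity.
We choose $R_j$ so that
$$
A(f_j)\ge j\Big(1+\sum_{l\le j}\big|\log|Q_l(u_j)|\big|\Big).
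$$
Theorem~\ref{key} gives a point $u^*$ of some $\Sigma_m$ whose ideal over
$\QQ$ is that of $Z$. By Lemma~\ref{closed}, $Z\subset\Sigma_m$.
\end{proof}

\begin{theo}\label{area}
There is a constant $K$, depending only on $N$ and the degrees, such that
every moving disc $(u,f)$ with $u(0)\notin\Sigma$ satisfies
$$
A(f)\le K\Big(\nu(u,f)+\log\frac{2}{\delta(u(0))}\Big).
$$
\end{theo}

\begin{proof}
Otherwise there are moving discs $(u_j,f_j)$ which violate the inequality
with $K=j$. As $\delta\le1$, we have $A_j\to\infty$, and both
$\nu(u_j,f_j)$ and $\log\delta(u_j(0))$ are $o(A_j)$. Let
$Q_1,\dots,Q_r\in\QQ[u]$ define $\Sigma$. The inequality of \L ojasiewicz
gives $c,e>0$ with $\max_l|Q_l(u)|\ge c\,\delta(u)^e$ for $\|u\|\le1$. So
along a subsequence one $Q_l$ satisfies $\log|Q_l(u_j(0))|=o(A_j)$. By
Theorem~\ref{key} it is nonzero at a point of $\Sigma$, which is absurd.
\end{proof}

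So far $s$ and $k$ were arbitrary. From now on we assume
$$
n:=N-s\ge1,\qquad k\ge n+1 .
$$
We call $u$ {\em transversal} if at each point of $\bar X_u$ the
differentials of $G_1,\dots,G_s$ and of those $F_i$ which vanish there are
linearly independent. Then $\bar X_u$ is a smooth complete intersection of
dimension $n$, the $C_i$ are smooth with normal crossings, and
$u\notin\cB$. The transversal configurations form a non-empty Zariski open
set $\cT\subset\cC$.

\begin{prop}\label{degrees}
We have $\Sigma\ne\cC$ if and only if $a+d\ge N+n+1$.
\end{prop}

The sufficiency is proved by the variational method of Clemens, Ein and
Voisin \cite{Vo}, which Pacienza and Rousseau \cite{PR} carried over to
complements. The lines which give the necessity go back to Zaidenberg
\cite{Za2}. We include the argument because we need it for several
components, and also for curves inside the boundary.

\begin{proof}
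Suppose first that $a+d\le N+n$. We look for a solution $x(t)=p+tq$ of
(\ref{curve}) with $m_i\in\{0,d_i\}$. This amounts to $a+s+d\le2N$
bihomogeneous equations on $\PP_N\times\PP_N$. Each $G_l$ contributes one
equation in $p$ alone and one in $q$ alone. Each $F_i$ contributes one
equation of one of these two kinds, according to the choice of $m_i$. All
other equations have positive degree in both $p$ and $q$. As $2s+k\le2N$,
we can arrange that at most $N$ equations are of each of the two kinds.
Then the product of the divisor classes of all the equations is nonzero. So
there is a solution for every $u$.

Now let $a+d\ge N+n+1$, and suppose that $\Sigma=\cC$. Fix $m\ge1$,
exponents $m_i$ and a set $I\subset\{1,\dots,k\}$. Consider the variety of
solutions $(u,x,(c_i))$ of (\ref{curve}) with $x(0)\ne0$, $\deg x=m$, and
$c_i=0$ exactly for $i\in I$. For some choice of these data it dominates
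$\cC$. By generic smoothness it has a point with $u\in\cT$ at which its
tangent space maps onto $\cC$.

At this point $x$ defines a non-constant map $\phi:\PP_1\to\PP_N$ with
$\phi^*\cO(1)=\cO(m)$. On $\PP_1$ consider
$$
\Psi:\cO(m)^{N+1}\oplus\cO^{k-|I|}\longrightarrow
\mathcal F:=\bigoplus_l\cO(a_lm)\oplus\bigoplus_i\cO(d_im),
$$
$$
\Psi(\xi,b)=\big(dG_l(x)\xi,\ dF_i(x)\xi-b_iF_i(x)\big),
$$
where $b=(b_i)_{i\notin I}$ and we put $b_i=0$ for $i\in I$. By
transversality $\Psi$ is surjective. Its kernel $\cE$ has rank $n+1-|I|$ and
degree $(N+1-a-d)m\le-nm$. It has the two generically independent sections
$(x,(d_i))$ and $(tx'(t),(m_i))$. So in a splitting of $\cE$ into line
bundles, two summands have non-negative degree. We will show that $\cE(m)$
is globally generated. Then $\deg\cE\ge-(n-1)m$, which is a contradiction.

Let $T$ be the vector space of triples $(\dot u,\xi,b)$, where
$\dot u\in\cC$ and $(\xi,b)$ is a global section of the source of $\Psi$,
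such that $\dot u(x)+\Psi(\xi,b)=0$. With $b_i=\dot c_i/c_i$ this is the
linearization of (\ref{curve}). Hence $T\to\cC$ is onto. Let $\mathcal M$ be
the kernel of the map $T\otimes\cO\to\mathcal F$ given by $\dot u(x)$. It is
the direct sum of a trivial bundle and of bundles $\phi^*M_e$, where $M_e$
is the kernel of $H^0(\PP_N,\cO(e))\otimes\cO\to\cO(e)$. The bundle $M_e(1)$
is generated by the sections $x_iP\otimes x_l-x_lP\otimes x_i$, with $P$ of
degree $e-1$. So $\mathcal M(m)$ is globally generated.

It remains to see that the natural map $\mathcal M\to\cE$ is onto. Let
$(\xi_0,b)$ lie in the fibre of $\cE$ at a point $t$. Choose a constant
matrix $H$ with $Hx(t)=\xi_0$, and define $\dot u$ by the forms
$$
\dot G_l(y)=-dG_l(y)Hy,\qquad \dot F_i(y)=-dF_i(y)Hy+b_iF_i(y).
$$
Then $(\dot u,Hx,b)\in T$, and $\dot u(x)$ vanishes at $t$. This element of
the fibre of $\mathcal M$ maps to $(\xi_0,b)$.
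\end{proof}

\section{Area of Discs Versus Hyperbolicity}

Let $A(u)$ and $\lambda(u)$ be the suprema of $A(f)$ and of $\|f'(0)\|$ over
all holomorphic maps $f:\Delta\to X_u$. The space $X_u$ is hyperbolically
embedded in $\bar X_u$ if and only if $\lambda(u)<\infty$. In that case it
is complete hyperbolic, being the complement of a hypersurface section
\cite[\S3.3]{Ko}. The function
$$
\kappa(u)=\min\big\{\max_i|F_i(x)|^{1/d_i}:\ \|x\|=1,\ [x]\in\bar X_u\big\}
$$
has a positive lower bound on each compact subset of $\cC\setminus\cB$.

\begin{theo}\label{main}
Let $n=N-s\ge1$, $k\ge n+1$ and $a+d\ge N+n+1$. Then $\Sigma$ is a proper
algebraic subset of $\cC$, and the following holds.
\begin{itemize}
\item[a)] For every $u\notin\Sigma$, the space $X_u$ is complete hyperbolic
and hyperbolically embedded in $\bar X_u$. If $\|u\|=1$, then
$$
A(u)\le K\log\frac2{\delta(u)},\qquad
\lambda(u)\le\frac{K}{\kappa(u)}\log\frac2{\delta(u)},
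$$
where $K$ depends only on $N$ and the degrees.
\item[b)] For $u\in\cT\cap\Sigma$, the space $X_u$ is not hyperbolically
embedded in $\bar X_u$.
\item[c)] Let $\cT_0$ be a compact set of transversal configurations of norm
one. Then there is a constant $K_0$ such that for all
$u\in\cT_0\setminus\Sigma$
$$
K_0^{-1}\log\frac2{\delta(u)}\ \le\ \lambda(u)\ \le\
K_0\log\frac2{\delta(u)} .
$$
The same inequalities hold for $A(u)$.
\end{itemize}
\end{theo}

We need two lemmas. The first passes from areas to derivatives. For
hyperplanes a step of this kind is \cite[Theorem 4.2]{CE}.

\begin{lem}\label{deriv}
Let $\|u\|=1$, $u\notin\cB$ and $\kappa=\kappa(u)$. Every holomorphic map
$f:\Delta\to X_u$ satisfies
$\|f'(0)\|\le K\kappa^{-1}\big(A(f)+\log(2/\kappa)\big)$, with an absolute
constant $K$.
\end{lem}

\begin{proof}
Write $f=[x]$, $U=\log\|x\|$ and $h_i=d_i^{-1}\log|F_i(x)|$. The $h_i$ are
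harmonic, and
$$
\max h_i\le U\le\max h_i+\log(1/\kappa).
$$
We choose $x$ so that one $h_i$ which is largest at $0$ vanishes
identically. Then $U\ge0$, and $h_i(0)\le0$ for all $i$. Let $M$ be the mean
of $U$ on $|z|=1/2$. The Poisson integral gives $U\le3M$ on $\Delta_{1/4}$.
Harnack's inequality for $3M-h_i$ gives $h_i(z)\le24M|z|$ there. Hence
$$
U(z)\le\log(1/\kappa)+24M|z|\qquad(|z|\le1/4).
$$
Jensen's formula between the radii $1/48$ and $1/2$ now yields
$$
M\le\log(1/\kappa)+M/2+A(f)\log24 .
$$
Finally $\|x(0)\|\ge1$, and $\|x\|\le3/\kappa$ for $|z|\le1/(24M+4)$. So
Cauchy's estimate gives $\|f'(0)\|\le3(24M+4)/\kappa$.
\end{proof}

The second lemma produces large discs. It is a quantitative form of
Zaidenberg's observation \cite{Za1} that discs in a stratum of a normal
crossing divisor can be pushed into the complement.

\begin{lem}\label{lower}
For $\cT_0$ as above there are $c,\delta_0>0$ with the following property.
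If $u\in\cT_0$, $0<\delta\le\delta_0$ and $\delta(u)\le\delta$, then
$\lambda(u)\ge c\log(1/\delta)$.
\end{lem}

\begin{proof}
Choose $u^0\in\Sigma$ with $\|u-u^0\|\le\delta$. For small $\delta_0$ it lies
in a fixed compact subset of $\cT$. By Theorem~\ref{alg} it has a
normalized $\CC^*$-curve $x(t)$ of bounded degree. Let $c_i,m_i$ be as in
(\ref{curve}). The pairs $(u^0,x)$ lie in a compact set of such pairs, each
of which defines a non-constant morphism on $\CC^*$. Hence there are
uniform positive lower bounds for $\max|c_i|$, for $\|x\|$ on the unit
circle, and for the maximum of $\|[x]'\|$ on the unit circle. After a
rotation this maximum is attained at $t=1$.

Among the $k+1$ numbers $\eta=\delta^{4^{-l}}$, $0\le l\le k$, there is one
such that no $|c_i|$ lies in the interval $(\eta,\eta^{1/4})$. Put
$$
I=\{i:|c_i|\le\eta\},\qquad t(z)=\eta^{-\varepsilon z},\qquad
y(z)=x(t(z))\quad(z\in\Delta).
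$$
Below, $b$ stands for finitely many constants which depend only on $N$ and
the degrees. We fix $\varepsilon>0$ so that $b\varepsilon<1/8$ for all of
them. Then we take $\delta_0$ so small that all constant factors are
absorbed by $\eta^{-\varepsilon}$. From the bounds on the coefficients of
$x$ and on $\max|c_i|$ we get
$\eta^{b\varepsilon}\le\|y\|\le\eta^{-b\varepsilon}$ on $\Delta$.

Using the forms of $u$, define
$$
\Phi=\big(G_1,\dots,G_s,(F_i-\eta)_{i\in I}\big):\CC^{N+1}\to\CC^{s+|I|}.
$$
We want to solve $\Phi(\tilde y)=0$ with $\tilde y$ close to $y$. If
$s+|I|=0$, we take $\tilde y=y$. Otherwise note that
$\|\Phi(y)\|\le\eta^{1-b\varepsilon}$, because $\delta\le\eta$. So the forms
$G_l$ and $F_i$, $i\in I$, are uniformly small at $y/\|y\|$. By
transversality and the compactness of $\cT_0$, the largest maximal minor of
their Jacobian matrix at $y/\|y\|$ has a uniform positive lower bound. Hence
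at each point of $\Delta$ the largest maximal minor of $d\Phi(y)$ has
modulus between $\eta^{b\varepsilon}$ and $\eta^{-b\varepsilon}$.
Theorem~\ref{corona} and Cramer's rule give a holomorphic right inverse
$\Xi(z)$ of $d\Phi(y(z))$ with $\|\Xi\|\le\eta^{-b\varepsilon}$.

Consider the map $g\mapsto g-\Phi(y+\Xi g)$ on the closed ball of radius
$\eta^{3/4}$ in the space of bounded holomorphic maps
$\Delta\to\CC^{s+|I|}$. Its value at $0$ has norm at most
$\eta^{1-b\varepsilon}$, and its derivative has norm at most
$\eta^{3/4-b\varepsilon}$. So it is a contraction of the ball into itself.
Its fixed point gives $\tilde y=y+\Xi g$ with
$$
\Phi(\tilde y)=0,\qquad\|\tilde y-y\|\le\eta^{3/4-b\varepsilon}.
$$

For $i\in I$ we now have $F_i(\tilde y)=\eta\ne0$. For $i\notin I$,
$$
|F_i(\tilde y)-c_it^{m_i}|\le\eta^{3/4-b\varepsilon}
<\eta^{1/4+b\varepsilon}\le|c_it^{m_i}| .
$$
Thus $f=[\tilde y]$ maps $\Delta$ into $X_u$. By Cauchy's estimate
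$\|f'(0)\|$ differs by at most one from
$$
\|[y]'(0)\|=\varepsilon\log(1/\eta)\,\|[x]'(1)\| .
$$
Since $\log(1/\eta)\ge4^{-k}\log(1/\delta)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The set $\Sigma$ is algebraic and proper by Theorem~\ref{alg} and
Proposition~\ref{degrees}. The bound for $A(u)$ in a) is Theorem~\ref{area}
with constant $u$ and $\nu=0$. Changing the $F_i$ by $O(\kappa(u))$ creates
a base point, so $\delta(u)\le K\kappa(u)$. Lemma~\ref{deriv} therefore
gives the bound for $\lambda(u)$, and a) is proved. For b) we apply
Lemma~\ref{lower} to the single point $u/\|u\|$ and let $\delta\to0$.

The upper bounds in c) follow from a). If $\delta(u)$ is small, the lower
bound for $\lambda(u)$ is Lemma~\ref{lower}, and that for $A(u)$ follows
from it by Lemma~\ref{deriv}. For the remaining $u$ it suffices that
$\lambda$ and $A$ have positive lower bounds on $\cT_0$. This holds by
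compactness, since a small coordinate disc in $X_u$ persists when $u$ is
perturbed.
\end{proof}

For three components, Theorem~\ref{main} reads as follows.

\begin{theo}\label{three}
Consider either three curves in $\PP_2$ with $d_1+d_2+d_3\ge5$, or a surface
of degree $a$ in $\PP_3$ together with its sections by three surfaces with
$a+d_1+d_2+d_3\ge6$. Outside a proper algebraic set $\Sigma$ of
configurations, the complement of the three curves is complete hyperbolic
and hyperbolically embedded, and its discs satisfy {\rm(\ref{lawarea})}. On
compact sets of transversal configurations of norm one, the estimate
{\rm(\ref{law})} holds. For smaller degrees no transversal configuration has
a hyperbolically embedded complement.
\end{theo}

\begin{proof}
Take $k=3$ and $(N,s)=(2,0)$ or $(3,1)$. The last assertion follows from
Proposition~\ref{degrees} and Lemma~\ref{lower}, whose proof does not use
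the condition on $a+d$.
\end{proof}

In the range of degrees of \cite[Theorem 6.1]{DSW}, that theorem identifies
$\cT\cap\Sigma$. One component is a conic, and some line meets the other
two components in one point each, these being its two points on the conic.
So the constant $1/\lambda$ tends to zero like the reciprocal of the
logarithm of the distance from the set of these configurations. Note also
that on a surface without rational curves, every configuration without a
base point lies outside $\Sigma$. Thus Theorem~\ref{main}~a) contains
\cite[Theorem 6.2]{DSW} as well.

\begin{rem}\label{sharp}
Let $s=0$, and for the moment allow any $k$. Let $u^0$ be a configuration in
which each $F_i$ restricts to $x_0^{d_i}$ on the line $x_2=\dots=x_n=0$.
Given a nonzero homogeneous polynomial $Q$ on $\cC$, choose $u^1$ with
$Q(u^1)\ne0$, and put $u^\tau=u^0+\tau u^1$. For small $\tau$ we have
$|Q(u^\tau)|\ge c|\tau|^{\deg Q}$. So the distance of $u^\tau$ from
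$\{Q=0\}$ is at least a constant times $|\tau|^{\deg Q}$. On the other hand,
$X_{u^\tau}$ contains the points $[1:t:0:\dots:0]$ with
$|t|<R=c|\tau|^{-1/d}$.

The disc $t=R^z$ shows that $A(u^\tau)\ge c\log(1/|\tau|)$. Hence the
logarithm in (\ref{lawarea}) is optimal for all degrees, even if
$\cT\cap\Sigma$ is empty, and even if $\Sigma$ is enlarged.

The disc $t=Rz$ shows that $\lambda(u^\tau)\ge R$. If $k<n$, a general $u^0$
of the above form is transversal. Away from the point $[0:1:0:\dots:0]$ this
is Bertini's theorem. At that point the coefficients of $dx_2,\dots,dx_n$ in
the $k$ differentials $dF_i$ can be chosen freely. So for $k<n$ the function
$\lambda$ grows at least like a power near some transversal configurations,
and the upper bound in (\ref{law}) fails.
\end{rem}

\end{document}
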